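# Isentropes of real polynomials are acyclic but need not be path connected

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that level sets of topological entropy have the Čech cohomology of a point in the natural compact families of real polynomial maps of one or several intervals. Non-real critical points are allowed. We deduce Tresser's conjecture that isentropes are connected without any assumption on the critical points. The proof uses neither quasisymmetric rigidity nor density of hyperbolicity. We also exhibit a cubic isentrope that is not path connected, which disproves the conjecture of Bruin and van Strien that isentropes are contractible.

## 1. Introduction

Let $I=[-1,1]$ and let $h$ denote topological entropy. An *isentrope* is a level set of $h$ in a family of maps. Milnor conjectured that isentropes are connected among real polynomials of given degree and shape that preserve $I$ and $\partial I$ and have all their critical points in $I$.

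### Previous results

- The quadratic case is classical (see [MTh]), and Milnor and Tresser [MTr] proved the cubic case. Bruin and van Strien [BvS1] proved Milnor's conjecture in all degrees, using the rigidity theorem of [KSS].
- Kozlovski [K, Theorem 1] gave a shorter proof, also based on rigidity. He extended the result to maps of finite unions of intervals, and hence to compositions of polynomials with real critical points.
- Tresser conjectured that isentropes remain connected when non-real critical points are allowed. See [BvS1, §1.1], which reports progress by Cheraghi and van Strien on unimodal quartics. The problem is recorded as open in [K].
- Bruin and van Strien conjectured that all isentropes in Milnor's families are contractible [BvS1, §1.1]. In [BvS2] they found isentropes in higher degrees that are not locally connected. Their construction does not apply to cubics.

### New results

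Fix $d\ge2$ and $e_-,e_+\in\{\pm1\}$. We use the following *basic families*.

- $C$ consists of all real polynomials of degree at most $d$ with $f(I)\subset I$ and $f(\pm1)=e_\pm$.
- $C^+$ and $C^-$ are the subsets of $C$ where the coefficient of $t^d$ is $\ge0$ and $\le0$, respectively. We use them only when they contain a polynomial of degree $d$.

When $e_+=(-1)^de_-$, there are three more.

- $M\subset C$ consists of the maps with no turning point in $\mathbb R\setminus(-1,1)$.
- $P\subset M$ consists of the maps of degree $d$ with all complex critical points in $I$, together with the constant map if $d$ is even. This is the closure of Milnor's family.
- $Q\subset M$, for even $d$, consists of the maps with at most one turning point.

We also count $\{\mathrm{id}\}$ and $\{-\mathrm{id}\}$ as basic families.

Let $Y=Y_1\times\dots\times Y_N$ be a product of basic families, and let $\sigma$ be any self-map of $\{1,\dots,N\}$. An element $f=(f_k)\in Y$ acts on $N$ disjoint copies of $I$ by $f_k:I_k\to I_{\sigma(k)}$.

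**Theorem 1.** *If $0\le h_0\le h_1\le\max_Yh$, then $\{f\in Y:h_0\le h(f)\le h_1\}$ has the integral Čech cohomology of a point. In particular, every nonempty isentrope in $Y$ is connected and its higher Čech cohomology vanishes.*

Products of the families $P$ and the one-point families are Kozlovski's spaces, compactified by constant maps. Theorem 1 strengthens his conclusion and removes the hypothesis on critical points. We do not treat the variants in which boundary multipliers are constrained or degenerate critical points are excluded.

**Theorem 2 (Tresser's conjecture).** *Let $Y$ be one of $C^+,C^-,M,P,Q$. Every isentrope in $\{f\in Y:\deg f=d\}$ is connected.*

The sets $\{f\in C^\pm:\deg f=d\}$ are precisely the connected components of the space of all real polynomials of degree $d$ preserving $I$ and $\partial I$. The family $M$ covers the reading of the conjecture in which turning points outside $I$ are forbidden.

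**Theorem 3.** *Let $\lambda\in(2.22,2.224)$ be the root of $\lambda^4-2\lambda^3-2\lambda+2$. The set $A$ of real cubics with $f(I)\subset I$, $f(\pm1)=\mp1$ and $h(f)=\log\lambda$ is not path connected. It is therefore neither contractible nor locally connected.*

Every map in $A$ has two distinct critical points in $(-1,1)$. Thus $A$ is also an isentrope of the space used in [BvS1], and the contractibility conjecture is false. Theorem 3 also shows that Čech cohomology cannot be replaced by singular cohomology in Theorem 1.

### Method and quoted results

The main step shows that the maps having a prescribed finite set of orientation-reversing cycles form a contractible set. We use a version of Thurston's pullback iteration [DH] in which these cycles are marked and the critical values are left free.

Orientation-reversing cycles were used to measure entropy in [MTh, MTr]. Our gap estimate is modelled on the real Thurston algorithm of [dMvS, §II.4]; see also [vS]. The idea that the fixed set of a set-valued contraction is a retract appears in [R]. Theorem 3 combines constant-slope models, as in [K], with passage through a saddle-node, as in [BvS2].

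Besides standard algebraic topology and quasiconformal theory, we use the following facts.

**(a)** Entropy is continuous on polynomial self-maps of $I$ of bounded degree [Mis]. It is therefore continuous on $Y$, since $h(f)$ is the maximum, over the cycles of $\sigma$, of the entropy of the return map divided by the length of the cycle.

**(b)** (Misiurewicz; see [ALM, §4.3].) If an interval map $f$ has positive entropy, there are $n_j\to\infty$ and $s_j$ with $n_j^{-1}\log s_j\to h(f)$ such that $f^{n_j}$ has an $s_j$-horseshoe. An $s$-horseshoe consists of $s$ subintervals of an interval $J$, with disjoint interiors, whose images all contain $J$. Conversely, an $s$-horseshoe for $f^n$ gives $h(f)\ge n^{-1}\log s$.

**(c)** [MTh] A piecewise monotone interval map of entropy $\log\lambda>0$ is semiconjugate, by a continuous nondecreasing surjection, to an interval map that has slope $\pm\lambda$ on the image of each lap. The sign is the orientation of that lap.

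**(d)** (Fatou; see [Mi].) A polynomial of degree at least two has finitely many nonrepelling cycles. Each attracting or parabolic cycle attracts a critical orbit.

**(e)** (Teichmüller, Reich–Strebel; see [GL].) Each isotopy class of quasiconformal maps between spheres with $n\ge4$ marked points contains a unique map of least dilatation $K_0$. Unless it is conformal, its Beltrami coefficient is $\kappa|q|/q$. Here $0<\kappa<1$, and $q$ is a quadratic differential with $\int|q|=1$ whose only poles are simple poles at marked points. If $\mu$ is the Beltrami coefficient of any map in the class, then
$$K_0\le\int\frac{\bigl|1+\mu\,q/|q|\bigr|^2}{1-|\mu|^2}\,|q|.\tag{1}$$

## 2. Stratifying the families

The case $R=1$ of the next lemma is the usual parametrisation by critical values [dMvS, MTr].

**Lemma 4.** *Let $R\ne0$ be a polynomial with $R\ge0$ on $I$, and let $m_1,\dots,m_k$ be positive integers. For $a>0$ and $-1=c_0<c_1<\dots<c_k<c_{k+1}=1$, put*
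$$A_j=a\int_{c_j}^{c_{j+1}}R(t)\prod_{i=1}^k|t-c_i|^{m_i}\,dt,\qquad 0\le j\le k.$$
*Then $(a,c)\mapsto(A_j)$ is a homeomorphism onto $(0,\infty)^{k+1}$. Its inverse is jointly continuous in $(A_j)$ and $R$, for $R$ of bounded degree.*

*Proof.* A nonzero tangent vector changes $a\prod(t-c_i)^{m_i}$ by $B(t)\prod(t-c_i)^{m_i-1}$, where $B\ne0$ has degree at most $k$. Moving the limits of integration contributes nothing. If all $A_j$ had zero derivative, $B$ would vanish somewhere in each of the $k+1$ intervals $(c_j,c_{j+1})$, which is impossible. So the map is a local diffeomorphism.

If the $A_j$ stay in a compact subset of $(0,\infty)$, then so do $a$ and the gaps $c_{j+1}-c_j$. The map is therefore proper, hence a covering, hence a homeomorphism. The implicit function theorem gives the continuity in $R$. ∎

The *type* of a nonconstant $f\in C$ records its degree and the ordered list of multiplicities of its real critical points, together with their positions relative to $\pm1$. A *stratum* is the set of all maps in $C$ of one type. The constant map, if present, is a stratum by itself. Each basic family is a compact union of finitely many strata.

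In a nonconstant stratum $S$, write
$$f'=-e_-\,aR(t)\prod_{i=1}^k(c_i-t)^{m_i},$$
where the $c_i$ are the critical points in $(-1,1)$, and $R$ is positive there with leading coefficient $\pm1$. The possible $R$ form an open cell $\mathcal F$. Indeed, they are specified by their ordered real roots outside $I$ and by a monic factor of fixed degree that is positive on $\mathbb R$. Lemma 4 gives
$$S\cong V\times\mathcal F.\tag{2}$$
Here $V$ is the set of vectors $v=(f(c_i))\in I^k$ satisfying prescribed strict inequalities between consecutive terms of $e_-,v_1,\dots,v_k,e_+$.

The set $V$ is convex and relatively open in $I^k$. So $S$ is an orientable manifold with boundary, and its interior $S^\circ$ is an open cell. The boundary $\partial S$ consists of the maps for which some turning point in $(-1,1)$ has value $\pm1$. Choose $v^*\in V$ for which all maxima equal $1$ and all minima equal $-1$. At $v^*$, every lap maps onto $I$.

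The dimension of $S$ is the number of distinct real critical points other than $\pm1$, plus the number of non-real critical points counted with multiplicity. A limit of maps in $S$ leaves $S$ only if it is constant, or if critical points collide on $\mathbb R$, reach $\pm1$, or escape to infinity. Hence $\overline S\setminus S$ lies in strata of smaller dimension.

Strata of $Y=\prod Y_k$ are products of strata, and all these statements extend to them. Let $\ell_k$ be the number of laps of $f_k$ on $I$, with $\ell_k=0$ for a constant map. Then
$$\max_Sh=\max_{\gamma\text{ a cycle of }\sigma}\ \frac1{|\gamma|}\log^+\prod_{k\in\gamma}\ell_k.\tag{3}$$
The upper bound comes from counting laps, and it is attained at $v^*$.

We write $H_c^*$ for compactly supported Čech cohomology with integer coefficients. For an orientable $m$-manifold $X$ with boundary, Poincaré–Lefschetz duality gives $H_c^j(X)\cong H_{m-j}(X,\partial X)$.

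**Lemma 5.** *Each basic family $Y$ is a closed topological ball, and its interior $Y^\circ$ is a union of sets $S^\circ$ with $S$ a nonconstant stratum. Let $Y_b^\circ\subset Y^\circ$ consist of the maps with exactly $b$ turning points in $(-1,1)$. For the largest $b$ that occurs, $Y_b^\circ$ is an open cell. For every other $b$, $H_c^*(Y_b^\circ)=0$.*

*Proof.* The one-point families are trivial.

For $P$, list the critical values in order, with multiplicity. For a nonconstant map, equalities between consecutive terms of $e_-,v_1,\dots,v_{d-1},e_+$ determine the type. By Lemma 4, this list gives a continuous bijection from $P$ onto the convex polytope in $I^{d-1}$ defined by the weak alternating inequalities. It is a homeomorphism by compactness.

For $Q$, Lemma 4 identifies the family with the cone over the compact convex set
$$\Bigl\{R:\deg R\le d-2,\ R\ge0\text{ on }\mathbb R,\ \int_IR=1\Bigr\}.$$
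For both $P$ and $Q$, the interior is a single cell $S^\circ$.

The families $C$, $C^\pm$ and $M$ are convex bodies. The interior of $C$ is given by $|f|<1$ on $(-1,1)$ and $f'(\pm1)\ne0$. For $C^\pm$, add the condition $\deg f=d$. For $M$, add $\deg f=d$ and $f'\ne0$ on $\mathbb R\setminus(-1,1)$.

On $Y_b^\circ$, write $f'=-e_-aR\prod_{i=1}^b(c_i-t)$, where now the $c_i$ are the turning points in $(-1,1)$. They vary continuously on $Y_b^\circ$. Put $r=d-1-b$. By Lemma 4, $Y_b^\circ$ is the product of an open cell and the following convex set $\mathcal R_r$.

- For $C$: the polynomials of degree at most $r$ with $R\ge0$ on $I$, $R(\pm1)>0$ and $R(-1)+R(1)=1$.
- For $C^\pm$: the same, with a prescribed strict sign of the coefficient of $t^r$. This sign does not depend on $b$, because the parity of $b$ is fixed.
- For $M$: the monic polynomials of degree $r$ that are nonnegative on $\mathbb R$ and positive outside $(-1,1)$.

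Each $\mathcal R_r$ is a manifold whose boundary consists of the $R$ with a zero in $(-1,1)$. Such a zero has even multiplicity. Dividing or multiplying by squares shows that $\partial\mathcal R_r$ is empty exactly when $b$ is maximal. In that case $Y_b^\circ$ is an open cell.

Otherwise $r\ge2$, and $\partial\mathcal R_r$ is contractible. For $M$, use the contraction $R\mapsto s^rR(t/s)$ with $s$ decreasing from $1$ to $0$. For $C$ and $C^\pm$, the map
$$R\longmapsto R-(1-t^2)\min_{|u|<1}\frac{R(u)}{1-u^2}$$
retracts $\mathcal R_r$ onto its boundary. It respects the sign condition: for $r>2$ the top coefficient is unchanged, and for $r=2$ the prescribed sign must be positive and the coefficient does not decrease. Duality now gives $H_c^*(\mathcal R_r)=0$. ∎

## 3. Maps with prescribed orientation-reversing cycles

Fix a stratum $S$ of $Y$. Laps are taken to be open intervals, and they are labelled consistently throughout $S$.

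Consider a periodic sequence of laps $\omega=(L_0,L_1,\dots)$ such that $L_{j+1}\subset I_{\sigma(k)}$ whenever $L_j\subset I_k$. Let $n$ be its minimal period. Call $\omega$ *negative* if an odd number of $L_0,\dots,L_{n-1}$ are decreasing and $\omega$ visits some $I_k$ containing a turning point in its interior.

A map $f\in S$ *realises* $\omega$ if there is a point $x$ with $f^n(x)=x$ and $f^j(x)\in L_j$ for all $j$. The relevant branch of $f^n$ is decreasing. So $x$ is unique, and it persists and moves continuously under perturbation within $S$.

Let $\tau$ be the shift. For a finite nonempty $\tau$-invariant set $\Omega$ of negative sequences, let $U_\Omega\subset S$ be the open set of maps realising every element of $\Omega$.

**Proposition 6.** *The sets $U_\Omega$ and $U_\Omega\cap\partial S$ are nonempty and contractible.*

*Proof.* **Step 1: a contractible space of states.** Let $\Omega_k$ consist of the sequences in $\Omega$ that start in $I_k$. Give it the kneading order: compare the first laps that differ, and reverse the result if an odd number of decreasing laps precede them. Let $\Delta$ be the convex set of vectors $x\in(-1,1)^\Omega$ that are strictly increasing on each $\Omega_k$. Put
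$$W=\{(f,x)\in S\times\Delta:\ x_{\tau\omega}\in f(L_0(\omega))\text{ for all }\omega\in\Omega\},\qquad \partial W=W\cap(\partial S\times\Delta).$$

In the coordinates (2), move $v$ linearly to $v^*$, keeping $R$ and $x$ fixed. The image of each lap can only grow, and a turning value equal to $\pm1$ stays fixed. So both $W$ and $\partial W$ deformation retract onto $\{v^*\}\times\mathcal F\times\Delta$, and both are contractible.

For $(f,x)\in W$, define the *pullback* $y$ by $y_\omega\in L_0(\omega)$ and $f(y_\omega)=x_{\tau\omega}$. The definition of the order gives $y\in\Delta$. The set $W_0$ of states with $y=x$ projects homeomorphically onto $U_\Omega$. It therefore suffices to construct a retraction $W\to W_0$ that maps $\partial W$ into itself.

**Step 2: the iteration.** The indices $k$ with $\Omega_k\ne\emptyset$ form a union of cycles of $\sigma$. We consider only these indices and leave the other $f_k$ unchanged.

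Mark the $k$-th sphere at $\pm1$, $\infty$ and the points $x_\omega$ with $\omega\in\Omega_k$. Consider the orientation-preserving homeomorphisms that commute with complex conjugation, fix $\pm1,\infty$, and send each $x_\omega$ to $y_\omega$. By the Alexander trick in the upper half-plane, they lie in a single isotopy class. Let $\varphi_k$ be the extremal map in this class. By uniqueness, it commutes with conjugation.

Let $\psi_k$ be the quasiconformal map fixing $\pm1,\infty$ for which
$$\tilde f_k=\varphi_{\sigma(k)}\circ f_k\circ\psi_k^{-1}$$
is holomorphic. It also commutes with conjugation and is increasing on $\mathbb R$. Thus $\tilde f\in S$, and $\tilde f\in\partial S$ if $f\in\partial S$. The state $T(f,x)=(\tilde f,y)$ lies in $W$, and its pullback is $\psi(y)$. The map $T$ fixes $W_0$ pointwise.

The map $T$ is continuous. By compactness and uniqueness in (e), the Beltrami coefficient of $\varphi_k$ depends continuously on $(x,y)$, in the sense of almost everywhere convergence, with norm locally bounded away from $1$. The same holds for its pullback, so the maps $\psi_k$ vary continuously.

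Write $T^n(f,x)=(f^{(n)},x^{(n)})$, and let $\varphi^{(n)},\psi^{(n)}$ be the associated maps. Then
$$f^{(n)}\bigl(x^{(n+1)}_\omega\bigr)=x^{(n)}_{\tau\omega}.\tag{4}$$
The map $\varphi_k^{(n+1)}$ is extremal in the class of $\psi_k^{(n)}$. Hence the dilatations $K_{k,n}$ of $\varphi_k^{(n)}$ satisfy
$$K_{k,n+1}\le K_{\sigma(k),n}.\tag{5}$$

**Step 3: marked points stay apart.** Add the endpoints of the intervals as further labels. Let $\tau$ act on them as $f$ does, and assign to each endpoint its adjacent lap. Equation (4) still holds.

Consider pairs $(\omega,\eta)$ with $\omega\in\Omega$ and $\eta\ne\omega$ a label in the same interval. The map $\tau$ sends such pairs to such pairs. We claim that some iterate of each pair lies in two different laps.

This is clear if $\eta\in\Omega$. Suppose instead that an endpoint $\eta$ has itinerary $\omega$, of period $m$. A decreasing lap exchanges left and right endpoints, and an increasing lap does not. So for every $j$, the labels $\tau^j\eta$ and $\tau^{j+m}\eta$ are opposite endpoints adjacent to the same lap. Then $\omega$ visits no interval with a turning point, contrary to the definition of a negative sequence. This proves the claim.

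Choose $p$ so that every pair is separated within fewer than $p$ iterates. Let $B\ge1$ bound $|f_k'|$ and $|f_k''|$ on $I$ throughout the compact family $Y$. Applying $f^{(n)}$ turns a distance $\delta$ into a distance at most $B\delta$, and at most $B\delta^2$ if a turning point lies between the two points. Let $g_n$ be the least distance in $x^{(n)}$ among our pairs. By (4),
$$g_n\le Bg_{n+1},\qquad g_n\le B^{2p}g_{n+p}^2.$$
The second inequality gives $g_{n+p}\ge\min(g_n,B^{-2p})$. Hence
$$g_n\ge\min(B^{-p}g_0,B^{-2p})\quad\text{for all }n.$$
So there is a lower bound $g>0$ valid for all $n$ and all initial states near a given one.

**Step 4: uniform contraction.** Fix $k$ such that $f_k$ has a turning point in $(-1,1)$. Consider all triples $(u,x,y)$ such that:

- $u\in Y_k$ has a critical point in $I$;
- $x$ and $y$ are ordered configurations in $I$, indexed by $\Omega_{\sigma(k)}$ and $\Omega_k$, whose points are at distance at least $g$ from each other and from $\pm1$;
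- $u(y_\omega)=x_{\tau\omega}$ for all $\omega\in\Omega_k$.

These triples form a compact set. The last two conditions make $u$ nonconstant, so its degree $D$ is at least $2$.

Let $q$ and $\hat q$ be quadratic differentials of norm one with at most simple poles, located in $y\cup\{\pm1,\infty\}$ and $x\cup\{\pm1,\infty\}$ respectively. We claim that $q$ is not a constant multiple of $u^*\hat q$.

Suppose it is. The differential $\hat q$ has at least three finite poles $z_1,z_2,z_3$. Let $n_i$ be the number of noncritical preimages of $z_i$. These preimages are poles of $u^*\hat q$, so they lie in $y\cup\{\pm1\}$. On this set $u$ is injective, except that it may identify $1$ and $-1$. Thus two of the $n_i$ are at most $1$ and the third is at most $2$. Counting critical points gives
$$D-1\ge\sum_{i=1}^3\frac{D-n_i}2\ge\frac{3D-4}2.$$
So $D=2$. But then the two poles with $n_i\le1$ are distinct finite critical values of a quadratic polynomial. This contradiction proves the claim.

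It follows that
$$\operatorname{Re}\int q\,\frac{|u^*\hat q|}{u^*\hat q}<1.$$
The data $(u,x,y,q,\hat q)$ range over a compact set. The integral is continuous on this set, because $q$ varies continuously in $L^1$ and the unimodular factor converges almost everywhere along convergent sequences. So the left side is at most some $\theta\in(0,1)$.

Suppose $\varphi^{(n)}_{\sigma(k)}$ has Beltrami coefficient $\kappa|\hat q|/\hat q$. Then $\psi_k^{(n)}$ has coefficient $\kappa|u^*\hat q|/u^*\hat q$, where $u=f_k^{(n)}$. Apply (1), with $q$ the differential of $\varphi_k^{(n+1)}$:
$$K_{k,n+1}-1\le\frac{2\kappa(\kappa+\theta)}{1-\kappa^2}
=\frac{\kappa+\theta}{\kappa+1}\,(K_{\sigma(k),n}-1)
\le\frac{1+\theta}2\,(K_{\sigma(k),n}-1).$$
If either extremal map is conformal, the resulting inequality is immediate from (5).

Every cycle of $\sigma$ under consideration contains such an index $k$. Together with (5), this shows that $\max_k(K_{k,n}-1)$ decays geometrically, locally uniformly on $W$.

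**Step 5: the limit.** On each sphere put
$$\Phi_n=\varphi^{(n-1)}\circ\dots\circ\varphi^{(0)},\qquad \Psi_n=\psi^{(n-1)}\circ\dots\circ\psi^{(0)}.$$
These maps have uniformly bounded dilatation. For $m>n$, the maps $\Phi_m\Phi_n^{-1}$ and $\Psi_m\Psi_n^{-1}$ fix $\pm1,\infty$ and have dilatation tending to $1$ as $n\to\infty$, so they tend uniformly to the identity. Hence $\Phi_n$ and $\Psi_n$ converge to quasiconformal homeomorphisms $\Phi$ and $\Psi$, locally uniformly in the initial state.

Consequently $f_k^{(n)}\to f_k^\infty=\Phi_{\sigma(k)}\circ f_k\circ\Psi_k^{-1}$, where the subscripts now indicate the sphere. The limit $f^\infty$ has the same type as $f$, and it lies in $\partial S$ if $f$ does. Also
$$x^\infty:=\lim x^{(n)}=\Phi(x)=\Psi(x^{(1)}).$$
Since $\Psi$ carries the laps of $f$ to those of $f^\infty$, each $x_\omega^\infty$ lies in the correct open lap. By (4), $(f^\infty,x^\infty)\in W_0$. Thus $\lim T^n$ is the required retraction. ∎

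**Proposition 7.** *Let $h_0\ge0$, and suppose $U=\{f\in S:h(f)>h_0\}$ is nonempty. Then $U$ and $U\cap\partial S$ have the singular homology of a point.*

*Proof.* We show that every $f\in U$ lies in some $U_\Omega\subset U$. This suffices. The sets $U_\Omega$ contained in $U$ then form an open cover, which is closed under finite intersections because $U_\Omega\cap U_{\Omega'}=U_{\Omega\cup\Omega'}$. By Proposition 6 and Mayer–Vietoris, all finite unions of these sets are acyclic, and hence so is $U$. The same argument applies in $\partial S$.

Apply (b) to a return map that carries the entropy of $f$. We obtain an $s$-horseshoe $A_1,\dots,A_s\subset[\alpha,\beta]$ for $F=f^n$, numbered from left to right, such that $r=\lfloor(s-1)/3\rfloor$ satisfies $n^{-1}\log(r-2)>h_0$.

For $1\le i\le r$, choose an interval $J_i$ whose left endpoint lies in $A_{3i-1}$ and maps to $\beta$, and whose right endpoint lies in $A_{3i}$ and maps to $\alpha$. The closed intervals $J_i$ are disjoint and lie in $(\alpha,\beta)$.

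Let $i\ne j$ and let $m\ge3$ be odd. Taking successive subintervals gives $[a,a']\subset J_i$ with
$$F^l[a,a']\subset J_j\quad(0<l<m),\qquad F^m(a)=\beta,\qquad F^m(a')=\alpha.$$
The first fixed point $z$ of $F^m$ in $[a,a']$ has $(F^m)'(z)\le1$, and its minimal period under $F$ is $m$. By (d), we can choose $m$ so that $z$ is repelling. Then $(F^m)'(z)<-1$.

The $f$-orbit of $z$ therefore avoids critical points and endpoints, and its itinerary is negative. Let $n_0$ be the minimal period of that itinerary. The points $z$ and $f^{n_0}(z)$ are fixed by the same decreasing branch of $f^{nm}$, so they coincide. Thus $z$ realises its itinerary. Denote it by $z_{ij}$, so that $z_{ij}\in J_i$ and $F(z_{ij})\in J_j$.

Let $\Omega$ consist of the itineraries of all points in the orbits of $z_{i1}$ and $z_{ir}$, for $1<i<r$. For any $\tilde f\in U_\Omega$, the corresponding points are ordered and permuted exactly as they are for $f$. So the $r-2$ intervals bounded by the points corresponding to $z_{i1}$ and $z_{ir}$ form a horseshoe for $\tilde f^n$. Hence $h(\tilde f)>h_0$. ∎

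## 4. Proof of Theorem 1

We use the following consequence of the long exact sequence for $H_c^*$ and the five lemma. Suppose a locally compact space $X$ has a finite filtration by closed sets, and $X'\subset X$ is open. If $H_c^*(X'\cap Z)\to H_c^*(Z)$ is an isomorphism for every successive difference $Z$, then so is $H_c^*(X')\to H_c^*(X)$. In particular, $H_c^*(X)=0$ if every $H_c^*(Z)=0$.

This applies to the decomposition into strata, ordered by dimension. It also applies to the decomposition by numbers of turning points, since these numbers are lower semicontinuous.

By Lemma 5, $Y$ is a closed ball. Let $m$ be its dimension. Fix $s\ge0$ and put $U=\{f\in Y:h(f)>s\}$.

**Sublevel sets.** For each stratum $S$, Proposition 7 and duality give
$$H_c^j(U\cap S)\cong H_{\dim S-j}(U\cap S,\,U\cap\partial S)=0.$$
Therefore $\check H^*(Y,Y\setminus U)\cong H_c^*(U)=0$. So $\{h\le s\}$ is Čech acyclic.

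**Superlevel sets.** Suppose $U\ne\emptyset$. If $U$ meets a stratum $S$, then $U\cap S^\circ$ is acyclic by Proposition 7, since a manifold with boundary is homotopy equivalent to its interior. By duality, $H_c^*(U\cap S^\circ)\to H_c^*(S^\circ)$ is then an isomorphism.

For $b=(b_1,\dots,b_N)$, put $Y_b^\circ=\prod_k(Y_k)^\circ_{b_k}$. By (3), $U$ meets either all or none of the strata making up $Y_b^\circ$. Hence either $U\cap Y_b^\circ$ is empty, or
$$H_c^*(U\cap Y_b^\circ)\cong H_c^*(Y_b^\circ).$$

When every $b_k$ is maximal, the second alternative holds, because $U$ meets $Y^\circ$ and (3) is monotone in the lap numbers. For this $b$, the set $Y_b^\circ$ is an open $m$-cell. For every other $b$, Lemma 5 and the Künneth formula give $H_c^*(Y_b^\circ)=0$.

It follows that $H_c^*(U\cap Y^\circ)\cong H_c^*(\mathbb R^m)$. By duality $U\cap Y^\circ$ is acyclic, and therefore so is $U$.

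If $0<h_0\le\max_Yh$, the sets $\{h>s\}$ with $0\le s<h_0$ form a neighbourhood basis of the compact set $\{h\ge h_0\}$. So this set is Čech acyclic. If $h_0=0$, it is the ball $Y$.

**Conclusion.** The compact sets $\{h\ge h_0\}$ and $\{h\le h_1\}$ are Čech acyclic, and so is their union $Y$. By Mayer–Vietoris, their intersection is Čech acyclic. ∎

## 5. Proof of Theorem 2

Let $E=\{f\in Y:\deg f=d\}$, and fix a value $h_0$ of $h$ on $E$. Since $Y$ is a ball and $Y^\circ\subset E$, every connected open subset of $Y$ has connected intersection with $E$. By Theorem 1, the sets
$$B_\varepsilon=\{f\in E:|h(f)-h_0|<\varepsilon\}$$
are therefore connected. The set $E$ need not be compact, so before letting $\varepsilon\to0$ we use Branner–Hubbard stretching [BH].

Let $G_f$ be the Green function of $f$, and let $\gamma(f)$ be its maximum over the finite critical points. The function $\gamma$ is continuous on polynomials of degree $d$, and it is proper on the monic centred ones [BH]. Put $D=\{f\in E:\gamma(f)\le1\}$, and let $f_*$ be the affine map with $f_*(\pm1)=e_\pm$. We claim that
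$$\overline D\subset D\cup\{f_*\}.\tag{6}$$

Write $f\in D$ as $L^{-1}\circ p\circ L$, with $p$ monic and centred and $L(z)=\alpha z+\beta$. The polynomials $p$ range over a bounded set. Their filled Julia sets are uniformly bounded and contain $L(I)$. The leading coefficient of $f$ is $\alpha^{d-1}$, and $f''=\alpha\,p''\circ L$. So if the leading coefficient tends to zero, then $f''\to0$ on $I$. This proves (6).

For $f\in E$, put $s=1/\max(1,\gamma(f))$. Define an invariant Beltrami coefficient by
$$\mu_f=\frac{s-1}{s+1}\,\frac{\partial_{\bar z}G_f}{\partial_zG_f}$$
on the basin of infinity, and by $\mu_f=0$ elsewhere. Let $\chi_f$ be the quasiconformal map with this coefficient that fixes $\pm1,\infty$, and put $\rho(f)=\chi_f\circ f\circ\chi_f^{-1}$.

This conjugacy commutes with complex conjugation and multiplies the Green function by $s$. So $\rho(f)\in D$, and $\rho$ is the identity on $D$. The coefficients $t\mu_f$, $0\le t\le1$, give a path of constant entropy in $E$ from $f$ to $\rho(f)$. We do not assume that $\rho$ is continuous.

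*The set $B_\varepsilon\cap D$ is connected.* Suppose it is the disjoint union of nonempty relatively closed sets $D_1$ and $D_2$. We obtain a contradiction by showing that each $\rho^{-1}(D_i)$ is closed in $B_\varepsilon$.

Let $f_n\to f$ in $B_\varepsilon$, with $\rho(f_n)\in D_i$. The maps $\chi_{f_n}$ have bounded dilatation, so a subsequence converges to a quasiconformal map $\chi$. Then $\tilde f=\chi\circ f\circ\chi^{-1}=\lim\rho(f_n)$ lies in $D_i$. On the basin of infinity of $f$ we have $\mu_{f_n}\to\mu_f$ almost everywhere, so $\chi$ has coefficient $\mu_f$ there.

Thus $\chi\circ\chi_f^{-1}$ conjugates $\rho(f)$ to $\tilde f$ and is conformal on the basin of infinity. Scaling its Beltrami coefficient gives a path in $E$ from $\rho(f)$ to $\tilde f$ along which $h$ and $\gamma$ are constant. Hence $\rho(f)\in D_i$, as required.

The nested intersection $Z=\bigcap_\varepsilon\overline{B_\varepsilon\cap D}$ is therefore connected. Let $E_0$ be the $h_0$-isentrope in $E$. By (6), $Z$ equals $E_0\cap D$, possibly with $f_*$ added. Every point of $E_0$ is joined to $Z$ by a path in $E_0$.

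If $f_*\notin Z$, this proves that $E_0$ is connected. If $f_*\in Z$, then $h_0=0$ and $E_0\cup\{f_*\}$ is connected. Maps near $f_*$ are monotone or contracting on $I$, so they have zero entropy. Hence $f_*$ has an open neighbourhood $O$ in $Y$ such that $O\cap E$ is connected and contained in $E_0$. Removing $f_*$ therefore does not disconnect $E_0\cup\{f_*\}$. ∎

## 6. Proof of Theorem 3

We show that no path in $A$ can pass through a certain saddle-node bifurcation.

### Step 1: the constant-slope model

Every $f\in A$ has a minimum $c_1$ and a maximum $c_2$, with $-1<c_1<c_2<1$. For each $f$, choose a semiconjugacy $H$ as in (c). Since $\lambda>2$, all three laps of the model are nondegenerate. Normalise so that $H(c_1)=0$ and $H(c_2)=1$. Then
$$H\circ f=q_e\circ H,\qquad q_e(x)=e+\lambda\min(|x|,\,2-x),\qquad e=H(f(c_1)).$$
The map $q_e$ exchanges the endpoints of $H(I)$. This forces $H(I)$ to have length $2\lambda/(\lambda-1)<4$.

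Put $\kappa=e/(\lambda-1)$. On $[0,1]$ we have
$$q_e(x)+\kappa=\lambda(x+\kappa).\tag{7}$$

The equation for $\lambda$ says that $\lambda^2(\lambda-2)=2-2/\lambda$. The bounds on $\lambda$ give $p:=2\lambda(\lambda-2)\in(0,1)$. So $q_0$ has the following orbits:
$$1\mapsto\lambda\mapsto\lambda(2-\lambda)\mapsto2-2/\lambda\mapsto2\mapsto0,\tag{8}$$
$$2/\lambda^2\mapsto2/\lambda\mapsto2\mapsto0,\tag{9}$$
$$4/\lambda^2\mapsto4/\lambda\mapsto2\lambda-4\mapsto p\mapsto4-4/\lambda\mapsto4-2\lambda\mapsto p.\tag{10}$$
The orbit (10) avoids the turning points $0$ and $1$. The four intermediate points in (8) lie in decreasing laps. Hence, for small $e>0$,
$$q_e^5(1)=(1-\lambda+\lambda^2-\lambda^3+\lambda^4)e=(2\lambda^3-1)\kappa,\qquad q_e^3(0)=(\lambda^3-1)\kappa.\tag{11}$$

### Step 2: a path would have to reach a saddle-node

Let $O=\{f\in A:f(x)>x\text{ on }[c_1,c_2]\}$. This set is open in $A$.

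It is not all of $A$. Along the family of odd maps $(a-1)x-ax^3$, $0\le a\le4$, the entropy runs from $0$ to $\log3$. So one of these maps lies in $A$, and it fixes $0\in(c_1,c_2)$.

It is also nonempty. Along the edge $f(c_2)=1$ of the cubic family $P$, the entropy again runs from $0$ to $\log3$. For a map in $A$ on this edge, $H(I)=[-1,e+\lambda]$. Comparing lengths gives $e=(1+2\lambda-\lambda^2)/(\lambda-1)>0$. Thus $q_e(x)>x$ on $[0,1]$, and the map lies in $O$.

Suppose $A$ is path connected. Then there is a path $f_t$ in $A$ with $f_0\notin O$ and $f_t\in O$ for $0<t\le1$. Write $H_t,e_t,\kappa_t$ for the associated data. The critical points vary continuously with $t$, and we suppress this dependence.

We have $f_0(x)\ge x$ on $[c_1,c_2]$, with equality at some point $\alpha$. Since $f_0'(c_1)=0$, we have $\alpha\ne c_1$. Also $\alpha\ne c_2$, since otherwise the model would map $[0,1]$ into itself with slope $\lambda$. So $\alpha$ is a double root of the cubic $f_0(x)-x$, and it is the only root in $[c_1,c_2]$.

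The $f_0$-orbit of $c_1$ increases to $\alpha$. By (7), this forces $e_0=0$, and hence $H_0=0$ on $[c_1,\alpha]$.

For $t>0$, the orbit of $c_1$ increases until it passes $c_2$, so $e_t>0$. For fixed $n$ and small $t$, its first $n$ iterates lie in $[c_1,c_2]$, so $(\lambda^n-1)\kappa_t\le1$. Thus $e_t\to0$ as $t\to0$.

We also have
$$t_j\to0,\ x_j\to x\quad\Longrightarrow\quad H_{t_j}(x_j)\to H_0(x).\tag{12}$$
To see this, fix $m$ and take any subsequence along which the first $m$ iterates of $x_j$ visit the same closed laps. The $f_0$-orbit of $x$ visits those closed laps too. Applying the inverse branches of the models gives $|H_{t_j}(x_j)-H_0(x)|\le8\lambda^{-m}+\kappa_{t_j}$, which proves (12).

Put $u_t=f_t^3(c_1)$ and $w_t=f_t^5(c_2)$. By (7), (11) and $\lambda>2$, we have $u_t<w_t<f_t(u_t)$ for small $t>0$. Hence $c_1<u_0\le w_0<\alpha$, and both critical orbits of $f_0$ converge to $\alpha$. Moreover, for small $t>0$,
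$$H_t(f_t^n(w_t))=2H_t(f_t^n(u_t))+\kappa_t,\tag{13}$$
provided that the earlier iterates of $u_t$ and $w_t$ lie in $[c_1,c_2]$.

### Step 3: two fibres of $H_0$

*The fibre $Z=H_0^{-1}(2/\lambda^2)$ is a nondegenerate interval.* By (9), $q_0^3$ changes sign at $2/\lambda^2$. So $f_0^3$ sends points just to the left and just to the right of $Z$ to opposite sides of $[c_1,\alpha]$. By continuity, $Z$ cannot be a point.

*The fibre $H_0^{-1}(4/\lambda^2)$ is a single point $y^*$.* Otherwise, by (10), $H_0^{-1}(p)$ is a nondegenerate interval that $f_0^3$ maps monotonically into itself. It then contains a periodic point with multiplier in $[-1,1]$. By (d), this cycle attracts a critical orbit. That is impossible, since both critical orbits converge to $\alpha$.

Both fibres lie in $(\alpha,c_2)$, and $Z$ lies to the left of $y^*$.

### Step 4: orbits through the gate

We claim that for every $y\in Z$ there are $t_n\to0$ such that
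$$f_{t_n}^n(u_{t_n})=y,\qquad f_{t_n}^n(w_{t_n})\to y^*,\tag{14}$$
with both orbits increasing inside $(c_1,c_2)$ up to time $n$.

The orbit of $u_0$ stays below $\alpha$, while for each small $t>0$ the orbit of $u_t$ eventually passes $y$. For large $n$, let $t_n$ be the least $t$ such that $\max_{j\le n}f_t^j(u_t)\ge y$. Then $t_n>0$ and $t_n\to0$. At $t_n$ the maximum equals $y$, and it is attained at $j=n$ because $f_{t_n}\in O$.

By (12),
$$2H_{t_n}(y)+\kappa_{t_n}\to4/\lambda^2<1.$$
Induction using (13) now shows that the orbit of $w_{t_n}$ stays in $(c_1,c_2)$ up to time $n$, and that $H_{t_n}(f_{t_n}^n(w_{t_n}))\to4/\lambda^2$. By (12) and Step 3, this gives (14).

### Step 5: distortion

Choose a compact interval $T$ in the open middle lap of $f_0$ that contains $[u_0,y^*]$ in its interior. For small $t$, the function $\log f_t'$ is Lipschitz on $T$ with a uniform constant $\Lambda$. For a compact interval $J\subset T$ containing no fixed point of $f_t$, put
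$$\|J\|_t=\int_J\frac{dx}{f_t(x)-x}.$$

If $x$ and $f_t(x)$ lie in $T$, the mean value theorem gives $f_t^2(x)-f_t(x)=f_t'(\xi)(f_t(x)-x)$ for some $\xi\in[x,f_t(x)]$. So pulling back by $f_t$ multiplies the density by $f_t'(x)/f_t'(\xi)$. The logarithm of this factor has absolute value at most $\Lambda(f_t(x)-x)$.

These bounds telescope along an orbit. If $J,f_t(J),\dots,f_t^j(J)$ lie in a subinterval of $T$ of length $s$, then
$$\exp(-\Lambda s)\,\|J\|_t\le\|f_t^j(J)\|_t\le\exp(\Lambda s)\,\|J\|_t.\tag{15}$$

Let $g$ be the inverse of the middle branch of $f_0$, and put $s_k=g^k(y^*)-f_0^k(u_0)$. Both terms tend to $\alpha$, so $s_k\to0$.

Fix $k$ and $y\in Z$. Apply (15) with $t=t_n$, $J=f_{t_n}^k[u_{t_n},w_{t_n}]$ and $j=n-2k$. Letting $n\to\infty$ and using (14), we obtain
$$\exp(-\Lambda s_k)\,\|f_0^k[u_0,w_0]\|_0\le\|g^k[y,y^*]\|_0\le\exp(\Lambda s_k)\,\|f_0^k[u_0,w_0]\|_0.$$

The outer terms do not depend on $y$. Choose $y_1<y_2$ in $Z$. Then
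$$\frac{\|g^k[y_1,y_2]\|_0}{\|g^k[y_2,y^*]\|_0}\le\exp(2\Lambda s_k)-1\longrightarrow0.$$
On the other hand, (15) with $t=0$ and $s=|T|$ bounds the numerator and the denominator above and below by positive constants independent of $k$. This contradiction shows that $A$ is not path connected, and hence not contractible.

Finally, $A$ is compact and connected by Theorem 1. A locally connected metric continuum is path connected, so $A$ is not locally connected. ∎
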